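\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calG}{\mathcal G}
\newcommand{\calS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Random permutations with exponentially large coefficients]{Strong convergence of random permutations with matrix coefficients of exponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

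\begin{abstract}
Let $\rho_n$ be the $(n-1)$-dimensional representation of a free group defined by independent uniformly random permutations of $n$ points. We prove that $\rho_n$ converges strongly to the regular representation even when the test polynomials have matrix coefficients of dimension $e^{o(n)}$. This is false in dimension $e^{Cn\log n}$, so the critical dimension is $\exp(n^{1+o(1)})$; earlier results reached quasi-polynomial dimension. As an application, every degree $N$ cover of a fixed compact hyperbolic surface has a further cover of degree $O(\log N)$ with nearly optimal relative spectral gap, and the same holds for regular graphs of even degree. The proof carries the polynomial method to an order proportional to $n$, using a weight built from local subgraph counts.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on $g_1,\dots,g_r$, where $r\geq 2$, and let $\varphi_n:F\to S_n$ be a uniformly random homomorphism. The Schreier graph of $\varphi_n$ is locally a tree, so one expects operators built from $\varphi_n$ to have nearly the same norm as their counterparts on $F$. To make this precise, let $U$ be the permutation representation of $\varphi_n$ on $\bbC^n$, let $\rho_n$ be its restriction to the vectors with sum zero, and let $\lambda$ be the regular representation of $F$. A \emph{polynomial of degree at most $\ell$ and dimension $D$} is an element
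\[
P=\sum_{|w|\leq \ell}a_w\otimes w\in M_D(\bbC)\otimes\bbC[F],
\]
and we put $\pi(P)=\sum_w a_w\otimes\pi(w)$ for a unitary representation $\pi$. Bordenave and Collins \cite{BC19} proved that $\rho_n$ \emph{converges strongly}: for each fixed $P$,
\begin{equation}\label{eq:BC}
\|\rho_n(P)\|\longrightarrow\|\lambda(P)\|\quad\text{in probability as }n\to\infty.
\end{equation}

In applications the coefficients $a_w$ describe the object to which the permutations are coupled, such as the base of a covering or a flat bundle. This object may be far larger than $n$. One therefore asks how fast $D$ can grow with $n$ before \eqref{eq:BC} breaks down. The question goes back to work of Pisier \cite{Pi14} on Gaussian matrices, and it is among the open problems discussed in \cite{vH25}.

For permutations, the best result we know of is in \cite{BC23}. It allows quasi-polynomial dimension, meaning that $\log D$ is bounded by a fixed power of $\log n$. We show that $\log D$ can be proportional to $n$.

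\begin{thm}\label{thm:main}
Let $r\geq2$, $\ell\geq1$ and $\eps>0$. There are $c,C>0$ and events $\Omega_n$ with $\bbP(\Omega_n)\geq 1-C/n$, all depending only on $r,\ell,\eps$, with the following property. For all $n\geq2$ and $D\geq1$, and every polynomial $P$ of degree at most $\ell$ and dimension $D$,
\begin{equation}\label{eq:main}
\bbP\Big(\Omega_n\cap\Big\{\big|\|\rho_n(P)\|-\|\lambda(P)\|\big|>\eps\|\lambda(P)\|\Big\}\Big)\leq CDe^{-cn}.
\end{equation}
In particular, $\|\rho_n(P_n)\|/\|\lambda(P_n)\|\to1$ in probability for every sequence of nonzero polynomials $P_n$ of bounded degree and dimension $e^{o(n)}$.
\end{thm}

The event $\Omega_n$ cannot be omitted. With probability $n^{-r}$ all generators fix the point $1$, and then $\sum_s\rho_n(g_s+g_s^{-1})$ has norm $2r$ rather than $2\sqrt{2r-1}$.

How far is Theorem~\ref{thm:main} from optimal? Let $\pi$ be the direct sum of all $(n!)^r$ possible values of $\rho_n$, and set
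\begin{equation}\label{eq:adj}
P=\sum_{s=1}^r\big(\pi(g_s)\otimes g_s+\pi(g_s)^{-1}\otimes g_s^{-1}\big).
\end{equation}
Fell's absorption principle and Kesten's theorem give $\|\lambda(P)\|=2\sqrt{2r-1}$. On the other hand, $\pi\otimes\rho_n$ always has an invariant vector, so $\|\rho_n(P)\|=2r$. The dimension here is at most $e^{rn\log n}$. Thus the critical dimension for random permutations is
\[
\exp\big(n^{1+o(1)}\big).
\]
We do not decide what happens when $\log D$ lies between $n$ and $n\log n$.

Because the error in \eqref{eq:main} is exponentially small, the coefficients may even depend on the permutations if their dimension is not too large.

\begin{cor}\label{cor:uniform}
There are $c,C>0$, depending on $r,\ell,\eps$, such that with probability at least $1-C/n$,
\[
(1-\eps)\|\lambda(P)\|\leq\|\rho_n(P)\|\leq(1+\eps)\|\lambda(P)\|
\]
simultaneously for all $P$ of degree at most $\ell$ and dimension at most $c\sqrt n$.
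\end{cor}

Our second theorem concerns covers. The \emph{new} eigenvalues of a cover are those on the orthogonal complement of the functions lifted from the base.

\begin{thm}\label{thm:cover}
Let $0<\eps<1/4$ and $N\geq2$.
\begin{enumerate}
\item For each compact connected orientable hyperbolic surface $X$ there is $C=C(X,\eps)$ with the following property. If $X'\to X$ is a cover of degree $N$ and $n\geq C\log N$, then $X'$ has a cover of degree $n$ with no new Laplace eigenvalue in $[0,1/4-\eps]$.
\item For each $r\geq2$ there is $C=C(r,\eps)$ with the following property. If $n\geq C\log N$, then every $2r$-regular graph on $N$ vertices has a cover of degree $n$ whose new adjacency eigenvalues have absolute value at most $2\sqrt{2r-1}+\eps$.
\end{enumerate}
\end{thm}

No expansion or girth assumption is placed on $X'$ or on the base graph. The covers are built from boundedly many random permutations of $n$ points; they are not uniformly random covers.

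\subsection{Framework for general random representations}

The upper bound in Theorem~\ref{thm:main} comes from a criterion that does not refer to permutations. Let $\Gamma$ be a group with a fixed finite generating set. Word length, polynomials and $\lambda$ are defined as before.

\begin{thm}\label{thm:general}
Let $\pi_n$ be a random unitary representation of $\Gamma$ of dimension at most $n$, and let $\Omega_n$ be an event. Fix $\ell\geq1$, $\theta\geq1$ and an integer $C_0\geq1$. Suppose there are real random variables $W_{m,n}$, for $m\geq1$ and $n\geq C_0m$, with the following properties.
\begin{enumerate}
\item \emph{Approximation of the event:}
\begin{equation}\label{eq:H1}
\bbE\,|W_{m,n}-\one_{\Omega_n}|\leq(C_0m/n)^m.
\end{equation}
\item \emph{Rational expansion:} For each integer $q\geq C_0m$ there is a polynomial $Q(x)=\prod_i(1-t_ix)$, with at most $C_0q$ factors and $0\leq t_i\leq C_0q$, such that for $|w|\leq q$,
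\begin{equation}\label{eq:H2}
\frac1n\bbE\big[W_{m,n}\tr\pi_n(w)\big]=\frac{R_w(1/n)}{Q(1/n)},\qquad n\geq C_0q.
\end{equation}
Here $R_w$ is a polynomial of degree at most $C_0q$, and neither $R_w$ nor $Q$ depends on $n$.
\item \emph{Outliers of a fixed polynomial:} For each self-adjoint $P$ of degree at most $\ell$ with $\|\lambda(P)\|=1$, and each $m\geq1$,
\begin{equation}\label{eq:H3}
\bbP\big(\Omega_n\cap\{\|\pi_n(P)\|>\theta\}\big)=O_{P,m}(n^{-m}).
\end{equation}
\end{enumerate}
Then for each $\eps>0$ there are $c,C>0$, depending only on $\Gamma,\ell,\theta,C_0,\eps$, such that every $P$ of degree at most $\ell$ and dimension $D$ satisfies
\[
\bbP\big(\Omega_n\cap\{\|\pi_n(P)\|>(\theta+\eps)\|\lambda(P)\|\}\big)\leq CDe^{-cn}.
\]
\end{thm}

The implied constant in \eqref{eq:H3} may depend on $P$ in an arbitrary way. The point of the theorem is that this qualitative input produces a bound which is linear in $D$.

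\subsection{Previous work}\leavevmode

\noindent\emph{Gaussian and unitary matrices.} Strong convergence was discovered by Haagerup and Thorbj{\o}rnsen \cite{HT05} for Gaussian matrices. For these matrices, Pisier \cite{Pi14} obtained norm bounds up to a constant factor in dimension $e^{o(n)}$, and observed that they fail in dimension $e^{Cn^2}$. Example \eqref{eq:adj} is the permutation version of his observation. Hayes \cite{Ha22} reduced the Peterson--Thom conjecture to a case with $D=n$, which drew much attention to growing coefficients. For Haar unitaries, Bordenave and Collins \cite{BC23} reached $D=\exp(n^\alpha)$ for some $\alpha>0$; see also Magee and de la Salle \cite{MdlS24}. Chen, Garza-Vargas and van Handel \cite{CGvH24} then proved strong convergence in dimension $e^{o(n)}$ for the Gaussian ensembles, and for the compact groups with a logarithmic loss in the exponent.

\noindent\emph{Permutations.} The proofs in \cite{BC19,BC23} use non-backtracking operators on graphs without small subgraphs containing two cycles, known as tangles. The second of these papers also gives a lower bound on the norm that is uniform in $D$. The polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH24} gives a much shorter proof of \eqref{eq:BC}. Its error probability is of order $D/n$, so it requires $D=o(n)$. Magee, Puder and van Handel \cite[Theorem 6.1]{MPvH25} obtained a bound of the same form for uniformly random permutation representations of surface groups. Theorem~\ref{thm:main} does not cover that model.

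\noindent\emph{Covers.} Hide and Magee \cite{HM23} deduced nearly optimal spectral gaps for hyperbolic surfaces from strong convergence, and Louder and Magee \cite{LM25} treated covers of a compact base. Hide, Macera and Thomas \cite{HMT25} found a polynomial rate for uniformly random covers. For graphs, Marcus, Spielman and Srivastava \cite{MSS15} and Hall, Puder and Sawin \cite{HPS18} construct covers of every degree whose new eigenvalues satisfy the Ramanujan bound at one end of the spectrum. Bilu and Linial \cite{BL06} control both ends for double covers, with a loss that grows with the valency. Theorem~\ref{thm:cover} controls both ends up to $\eps$, at the price of logarithmic degree.

\subsection{Proof idea}

Let $P$ be self-adjoint with $\|\lambda(P)\|=1$. The inequality $\|\rho_n(P)\|^p\leq\tr\rho_n(P)^p$, for even $p$, loses a factor $Dn$. To absorb this factor we need $p$ comparable to $\log D$, hence to $n$. But the expectation of such a high moment is dominated by rare dense subgraphs of the Schreier graph. These make the coefficients of the $1/n$ expansion too large.

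A related device appears in the work of Kim and Tao \cite{KT26} on eigenfunctions of random covers. They apply the polynomial method to local statistics, namely counts of common fixed points of several words. Before doing so they subtract the tuples of words that generate a cyclic group, which removes the leading coefficient of the expansion. We use the same kind of statistics to correct the first $m$ coefficients, with $m$ proportional to $n$. In our problem the cyclic configurations are harmless and the dense ones must be subtracted. Morphisms from a connected labelled graph to the Schreier graph are exactly the common fixed points of its fundamental group, and our weight $W_{m,n}$ is a signed sum of subgraph counts of this type. It agrees up to order $n^{-m}$ with the indicator that no small subgraph is dense. Inclusion--exclusion over tangles was used earlier by Friedman and Kohler \cite{FK14}, following \cite{Fr08}, and by Anantharaman and Monk \cite{AM24}.

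Next we show that the first $m$ coefficients of the weighted expansion, viewed as distributions, are supported near $[-1,1]$. As in \cite{CGvH24}, we deduce this from a tail estimate for fixed $P$ and do not compute the coefficients. That paper uses Gaussian-type concentration of the norm, which fails for permutations. Instead we split a test vector into its large and small entries, in the spirit of Kahn and Szemer\'edi \cite{FKS89}. The large entries lie on a sparse subgraph, which is close to an average of graphs with cyclic fundamental groups. The small entries define a Lipschitz function of the permutations, and this function concentrates.

Finally, we need the polynomial method at order $m\asymp n$. We allow losses of size $C^m$ throughout, which permits a simple use of the Remez inequality and of the maximum principle. These losses are recovered by taking $p$ to be a large multiple of $m$.

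\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:prelim} we count dense subgraphs, collect standard tools, and prove an interpolation lemma.
\item In \S\ref{s:general} we prove Theorem~\ref{thm:general}. The argument in \S\ref{ss:general} assumes Proposition~\ref{prop:expansion}, which is proved in \S\ref{ss:expansion}.
\item In \S\ref{s:outliers} we verify \eqref{eq:H3} for random permutations.
\item In \S\ref{s:weight} we construct the weight and verify \eqref{eq:H1} and \eqref{eq:H2}. We then prove Theorem~\ref{thm:main}, Corollary~\ref{cor:uniform} and Theorem~\ref{thm:cover}.
\end{itemize}

\subsection*{Notation}
Traces are not normalized, and $(n)_k=n(n-1)\cdots(n-k+1)$. We write $K$ for the number of group elements of length at most $\ell$. Each $a_w$ is a matrix entry of $\lambda(P)$, so
\begin{equation}\label{eq:trivial}
\|a_w\|\leq\|\lambda(P)\|,\qquad\|\pi(P)\|\leq K\|\lambda(P)\|
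\end{equation}
for every unitary representation $\pi$. We call $P$ \emph{normalized} if it is self-adjoint and $\|\lambda(P)\|=1$. It suffices to prove all norm estimates for normalized $P$: replace $P$ by $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$, which doubles $D$, and rescale. For a function $h$ on $\bbR$ we put $\|h\|=\sup_{[-K,K]}|h|$. Unnumbered constants $c,C$ may change between occurrences. They never depend on $n$, $m$, $D$ or $P$ unless we say so.

\section{Preliminaries}\label{s:prelim}

\subsection{Schreier graphs}

The Schreier graph $G_n$ has vertices $1,\dots,n$ and an edge labelled $s$ from $i$ to $\varphi_n(g_s)i$, for each $i$ and $s$. A reduced word $w$ and a vertex $i$ determine a path from $i$ to $\varphi_n(w)i$, in which an inverse letter crosses an edge backwards.

A \emph{subgraph} is a set $H$ of edges. We write $|H|$ for its size and $v(H)$ for the number of vertices it touches. Fix an integer $b\geq1$. We call $H$ \emph{dense} if
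\[
|H|>(1+1/b)\,v(H).
\]

\begin{lem}\label{lem:dense}
There are $\beta\in(0,1)$ and $C$, depending only on $r$ and $b$, such that the following holds. The event
\[
\calS_n=\{G_n\text{ has no dense subgraph with at most $\beta n$ edges}\}
\]
has probability at least $1-C/n$. Moreover, for $m\geq1$,
\begin{equation}\label{eq:Z}
Z_m:=\sum_{\substack{H\subset G_n\text{ dense}\\2bm<|H|\leq\beta n}}3^{|H|}\qquad\text{satisfies}\qquad\bbE Z_m\leq(Cm/n)^m.
\end{equation}
\end{lem}

\begin{proof}
An edge is determined by its source and its label. Given a set of $v$ vertices, there are at most $2^{rv}$ ways to choose $t$ edges with sources in the set. The probability that all their targets lie in the set is at most $(v/n)^t$. So the expected number of subgraphs with $t$ edges and $v$ vertices is at most
\[
\binom nv2^{rv}(v/n)^t\leq(2^re)^v(v/n)^{t-v}.
\]
A dense subgraph has $t-v\geq\max(1,t/(2b))$. Summing over $v<t$, the expected number of dense subgraphs with $t\leq n$ edges is at most
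\begin{equation}\label{eq:count}
A^t(t/n)^{\max(1,t/(2b))},\qquad A=2^{r+1}e.
\end{equation}

Define $\beta$ by $3A(e\beta)^{1/(2b)}=1/2$ and put $z_t=(3A)^t(t/n)^{t/(2b)}$. Then $z_{t+1}\leq z_t/2$ whenever $t+1\leq\beta n$. Hence $\bbE Z_m\leq z_{2bm}=(3A)^{2bm}(2bm/n)^m$, which is \eqref{eq:Z}. The bound on $\bbP(\calS_n)$ follows from \eqref{eq:Z} with $m=1$, together with \eqref{eq:count} for $t\leq2b$.
\end{proof}

\subsection{Preliminary lemmas}

The first lemma holds because the quasi-regular representation of an amenable subgroup is weakly contained in $\lambda$; see \cite[Appendices F and G]{BHV08}.

\begin{lem}\label{lem:cyclic}
Let $\Lambda\leq F$ be trivial or cyclic, and let $\lambda_{F/\Lambda}$ be the representation of $F$ on $\ell^2(F/\Lambda)$. Then $\|\lambda_{F/\Lambda}(P)\|\leq\|\lambda(P)\|$ for every polynomial $P$.
\end{lem}

The second is Maurey's inequality \cite{Ma79}. It follows from Azuma's inequality when the $rn$ values of the permutations are revealed one at a time.

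\begin{lem}\label{lem:maurey}
Suppose that $f:S_n^r\to\bbR$ changes by at most $\eta$ when one coordinate is multiplied by a transposition. Under the uniform measure, for $t>0$,
\[
\bbP(f\geq\bbE f+t)\leq\exp\big(-t^2/(2rn\eta^2)\big).
\]
\end{lem}

The third consists of two classical polynomial inequalities; see \cite{BE95}.

\begin{lem}[Remez and Bernstein]\label{lem:remez}
Let $R$ be a real polynomial of degree at most $d$.
\begin{enumerate}
\item If $|R|\leq1$ on an interval $I$ outside a set of measure at most $s|I|$, where $s\leq1/2$, then $\sup_I|R|\leq e^{3d\sqrt s}$.
\item If $t\in\bbC$, $\alpha\geq0$ and $|t-1|+|t+1|\leq2\cosh\alpha$, then $|R(t)|\leq e^{d\alpha}\sup_{[-1,1]}|R|$.
\end{enumerate}
\end{lem}

\subsection{Interpolation}

The next lemma replaces the Markov inequality in the polynomial method. Sharper estimates of this kind appear in \cite{CR92,CGvH24}, but this one is enough for us.

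\begin{lem}\label{lem:interp}
Let $m\geq1$ and $d\geq4m$ be integers, and put $n_0=\lceil d^3/m^2\rceil$. Let $R$ be a real polynomial of degree at most $d$ with $|R(1/n)|\leq1$ for all integers $n\geq n_0$. Then
\[
|R(x)|\leq e^{7m}\qquad\text{for all }x\in\bbC\text{ with }|x|\leq\frac{m^2}{d^2n_0}.
\]
\end{lem}

\begin{proof}
Let $I=[0,1/n_0]$. The set $\{x\in I:|R(x)|>1\}$ is a union of at most $d+1$ intervals. None contains a point $1/n$, so each has length at most $n_0^{-2}$. Apply Lemma~\ref{lem:remez}(1) with $s=(d+1)/n_0\leq2m^2/d^2$. This gives $\sup_I|R|\leq e^{5m}$.

Now set $t=2n_0x-1$. For $x$ as in the statement, $|t+1|\leq2m^2/d^2$. Hence $|t-1|+|t+1|\leq2\cosh(2m/d)$, and Lemma~\ref{lem:remez}(2) contributes a further factor $e^{2m}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{s:general}

Fix a normalized polynomial $P$ of degree at most $\ell$ and dimension $D$, and an integer $m\geq1$. For a continuous function $h$ and $n\geq C_0m$, define
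\[
\psi_n(h)=\frac1{Dn}\bbE\big[W_{m,n}\tr h(\pi_n(P))\big].
\]
By \eqref{eq:H1} we have $\bbE|W_{m,n}|\leq2$. Together with \eqref{eq:trivial}, this gives
\begin{equation}\label{eq:apriori}
|\psi_n(h)|\leq2\|h\|.
\end{equation}
Let $T_j$ be the Chebyshev polynomials of $[-K,K]$, so that $T_j(K\cos t)=\cos jt$.

\subsection{Proof of Theorem~\ref{thm:general}}\label{ss:general}

The quantitative input is the following expansion, whose proof is postponed to \S\ref{ss:expansion}.

\begin{prop}\label{prop:expansion}
There are a constant $C_1=C_1(C_0,\ell)\geq C_0$ and linear functionals $\nu_0,\dots,\nu_{m-1}$ on polynomials with the following property. If $h$ is a real polynomial of degree at most $j$ and $y=1+j/m$, then
\begin{align}
|\nu_k(h)|&\leq C_1^m(C_1my^5)^k\|h\|,&&0\leq k<m,\label{eq:coeff}\\
\Big|\psi_n(h)-\sum_{k<m}\frac{\nu_k(h)}{n^k}\Big|&\leq\Big(\frac{C_1my^5}{n}\Big)^m\|h\|,&&n\geq C_0m.\label{eq:remainder}
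\end{align}
\end{prop}

Hypothesis \eqref{eq:H3} is used only in the next corollary.

\begin{cor}\label{cor:support}
Each $\nu_k$ extends to a distribution supported in $[-\theta,\theta]$.
\end{cor}

\begin{proof}
A smooth function $\chi$ has an expansion $\sum_jc_jT_j$ on $[-K,K]$, with $|c_j|\leq C_A(1+j)^{-A}\|\chi\|_{C^A[-K,K]}$ for every $A$. By \eqref{eq:coeff}, the formula $\nu_k(\chi)=\sum_jc_j\nu_k(T_j)$ defines a compactly supported distribution. Summing \eqref{eq:remainder} over $j$ gives
\[
\psi_n(\chi)=\sum_{k<m}\nu_k(\chi)n^{-k}+O(n^{-m}),\qquad n\to\infty.
\]
In this proof the implied constants may depend on $P$, $m$ and $\chi$. If $\chi$ vanishes on $[-\theta,\theta]$, then \eqref{eq:H1} and \eqref{eq:H3} give
\[
|\psi_n(\chi)|\leq\|\chi\|\Big(\bbE|W_{m,n}-\one_{\Omega_n}|+\bbP\big(\Omega_n\cap\{\|\pi_n(P)\|>\theta\}\big)\Big)=O(n^{-m}).
\]
Comparing the two expansions shows that $\nu_k(\chi)=0$ for all $k<m$.
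\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $\theta_1=\theta+\eps/4$ and $\theta_2=\theta+\eps/2$. For $n\geq C_1m$ define
\[
\nu=\sum_{k<m}n^{-k}\nu_k,\qquad\calG(z)=\nu\Big(\frac1{z-x}\Big).
\]
By Corollary~\ref{cor:support}, $\calG$ is holomorphic outside $[-\theta,\theta]$ and vanishes at infinity.

1. We first bound $\calG$ at a nonreal point $z$ of the circle $|z|=\theta_1$. Write $z=K(\zeta+\zeta^{-1})/2$ with $|\zeta|<1$, and put $\eta=1-|\zeta|$. We have $|\operatorname{Im}z|\leq K\eta/|\zeta|$ and $|\zeta|^{-1}\leq1+2\theta_1/K$, so $\eta\geq c|\operatorname{Im}z|$. The generating function of the Chebyshev polynomials gives
\[
\frac1{z-x}=\frac{4\zeta}{K(1-\zeta^2)}\Big(\frac12+\sum_{j\geq1}\zeta^jT_j(x)\Big),\qquad x\in[-K,K].
\]
By \eqref{eq:coeff} and the inequality $1+u\leq(10/\eta)e^{\eta u/10}$, valid for $u\geq0$,
\[
|\nu(T_j)|\leq mC_1^m(1+j/m)^{5m}\leq mC_1^m(10/\eta)^{5m}e^{\eta j/2}.
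\]
Since $|\zeta|^j\leq e^{-\eta j}$, we can sum over $j$ and obtain
\begin{equation}\label{eq:circle}
|\calG(z)|\leq C^m\eta^{-5m-2}\leq C^m|\operatorname{Im}z|^{-7m},\qquad|z|=\theta_1.
\end{equation}

2. Next we remove the singular factor from \eqref{eq:circle}. The function
\[
(1-\theta_1^2/z^2)^{7m}\calG(z)
\]
is holomorphic for $|z|>\theta$, including at infinity. On the circle $|z|=\theta_1$ we have $|1-\theta_1^2/z^2|=2|\operatorname{Im}z|/\theta_1$, so the function is bounded there by $C^m$. By the maximum principle the same bound holds for $|z|\geq\theta_1$. It follows that $|\calG|\leq C^m$ on $|z|=\theta_2$. Cauchy's formula now gives, for every $p\geq0$,
\begin{equation}\label{eq:moment}
|\nu(x^p)|=\Big|\frac1{2\pi i}\oint_{|z|=\theta_2}z^p\calG(z)\,dz\Big|\leq C_2^m\theta_2^p.
\end{equation}
Here $C_2\geq1$ does not depend on $p$, $m$, $n$ or $P$.

3. Choose an even integer $L$ with $C_2(\theta_2/(\theta+\eps))^L\leq e^{-1}$, and set
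\[
\kappa=\big(C_1(1+L)^5K^L\big)^{-1},\qquad m=\lfloor\kappa n\rfloor,\qquad p=Lm.
\]
We may assume $m\geq1$, since bounded $n$ can be absorbed into $C$. By \eqref{eq:H1}, \eqref{eq:remainder} and \eqref{eq:moment},
\begin{align*}
\frac1{Dn}\bbE\big[\one_{\Omega_n}\tr\pi_n(P)^p\big]
&\leq K^p\Big(\frac{C_0m}n\Big)^m+K^p\Big(\frac{C_1m(1+L)^5}n\Big)^m+C_2^m\theta_2^p\\
&\leq3C_2^m\theta_2^p.
\end{align*}
As $p$ is even, Markov's inequality yields
\[
\bbP\big(\Omega_n\cap\{\|\pi_n(P)\|>\theta+\eps\}\big)\leq3Dn\,C_2^m\Big(\frac{\theta_2}{\theta+\eps}\Big)^{Lm}\leq3Dn\,e^{-m}.
\]
The right side is at most $CDe^{-\kappa n/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:expansion}}\label{ss:expansion}

\begin{proof}
1. Set $q=C_0m+\ell j$ and $d=4C_0q$, and let $n_0$ be as in Lemma~\ref{lem:interp}. The polynomial $h(P)$ involves only words of length at most $q$. By \eqref{eq:H2},
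\[
\psi_n(h)=R(1/n)/Q(1/n),\qquad n\geq n_0,
\]
for a polynomial $R$ of degree at most $d$. Since $\psi_n(h)$ is real for all these $n$, the polynomial $R$ is real. We have $0<Q(1/n)\leq1$, so \eqref{eq:apriori} gives $|R(1/n)|\leq2\|h\|$.

Put $\varrho=m^2/(d^2n_0)$. Then $d\varrho\leq1/2$ and $d^2\varrho\leq m$. The polynomial $Q$ has at most $d$ factors, each with $t_i\leq d$. Hence $|Q(x)|\geq e^{-2d^2\varrho}\geq e^{-2m}$ for $|x|\leq\varrho$. With Lemma~\ref{lem:interp}, this shows that $R/Q$ is holomorphic on this disc and
\begin{equation}\label{eq:disc}
|R(x)/Q(x)|\leq2e^{9m}\|h\|,\qquad|x|\leq\varrho.
\end{equation}
Since $d\leq Cmy$, there is $C_3=C_3(C_0,\ell)$ with
\[
n_0\leq\varrho^{-1}\leq2d^5/m^4\leq C_3my^5.
\]

2. Let $\nu_k(h)$ be the $k$-th Taylor coefficient of $R/Q$ at zero. It is determined by the asymptotics of $\psi_n(h)$ as $n\to\infty$. Therefore it is linear in $h$ and independent of the choice of $j$. Cauchy's estimate and \eqref{eq:disc} give
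\[
|\nu_k(h)|\leq2e^{9m}(C_3my^5)^k\|h\|\qquad\text{for all }k\geq0,
\]
which proves \eqref{eq:coeff}.

Put $u=C_3my^5/n$. If $u\leq1/2$, then $n\geq n_0$, and the tail of the Taylor series bounds the left side of \eqref{eq:remainder} by $4e^{9m}u^m\|h\|$. If $u>1/2$, we estimate each term separately, using \eqref{eq:apriori}, and obtain the bound $(2+2me^{9m})(2u)^m\|h\|$. In both cases \eqref{eq:remainder} holds once $C_1$ is large enough.
\end{proof}

\section{Outliers of a fixed polynomial}\label{s:outliers}

We return to random permutations. Fix $\ell\geq1$ and $0<\eps<1$, and set $b=\lceil K\ell/\eps\rceil$. Let $\beta$ and $\calS_n$ be given by Lemma~\ref{lem:dense}. We write a vector $u\in\bbC^D\otimes\bbC^n$ as $(u_i)_{i\leq n}$ with $u_i\in\bbC^D$, and we abbreviate $\varphi_n(w)i$ to $wi$.

\begin{prop}\label{prop:outliers}
Let $P$ be a normalized polynomial of degree at most $\ell$. For all $n$ larger than a threshold depending on $P$,
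\[
\bbP\big(\calS_n\cap\{\|\rho_n(P)\|>1+3\eps\}\big)\leq e^{-cn}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:outliers}}

Vectors of small support are handled by a deterministic lemma, proved in \S\ref{ss:sparse}.

\begin{lem}\label{lem:sparse}
Suppose that $\calS_n$ holds and that $P$ is normalized of degree at most $\ell$. If $u$ is supported on at most $\beta n/(K\ell)$ vertices, then $\|U(P)u\|\leq(1+\eps)\|u\|$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:outliers}]
Define constants $A,B>0$ by
\[
A^2=\max(K\ell/\beta,\,4K/\eps),\qquad B=Ae^{2K/\eps}.
\]

1. We first treat vectors with small entries. Let $\mathcal V$ be the set of vectors $v$ with $\|v\|\leq1$ and $\max_i\|v_i\|\leq B/\sqrt n$ whose orthogonal projection onto the constant vectors has norm at most $1/A$. This set does not depend on $\varphi_n$. Put
\[
f(\varphi_n)=\max_{v\in\mathcal V}\big(|\langle U(P)v,v\rangle|-\|v\|^2\big).
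\]
The operator $U(P)$ preserves the constant vectors and their orthogonal complement, so
\[
f\leq\max(\|\rho_n(P)\|-1,0)+K/A^2.
\]
By \eqref{eq:BC} and \eqref{eq:trivial}, it follows that $\bbE f\leq\eps/2$ for large $n$.

Multiplying one generator by a transposition changes $\varphi_n(w)$ at no more than $2\ell$ points when $|w|\leq\ell$. It therefore changes $f$ by at most $4K\ell B^2/n$. Lemma~\ref{lem:maurey} gives, for large $n$,
\begin{equation}\label{eq:flat}
\bbP(f>\eps)\leq e^{-cn}.
\end{equation}

2. Let $u$ be any unit vector with $\sum_iu_i=0$. For $\tau>0$, let $u'$ be the restriction of $u$ to the vertices where $\|u_i\|>\tau$, and let $u''=u-u'$. Then
\[
|\langle U(P)u',u''\rangle|\leq\sum_{|w|\leq\ell}\sum_i\|u_i\|\,\|u_{wi}\|\,\one\{\|u_{wi}\|\leq\tau<\|u_i\|\}.
\]
Average over $\tau\in[A/\sqrt n,B/\sqrt n]$, with $\log\tau$ uniformly distributed. Since $st\log(s/t)\leq s^2$ for $s>t>0$, the average of the right side is at most $K/\log(B/A)=\eps/2$. Fix $\tau$ in this range with
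\begin{equation}\label{eq:cross}
|\langle U(P)u',u''\rangle|\leq\eps/2.
\end{equation}

3. The vector $u'$ is supported on at most $n/A^2$ vertices. By Cauchy--Schwarz, its projection onto the constant vectors has norm at most $1/A$. The projection of $u''$ is the negative of this, so $u''\in\mathcal V$. On the event $\calS_n\cap\{f\leq\eps\}$, Lemma~\ref{lem:sparse} and \eqref{eq:cross} give
\[
|\langle\rho_n(P)u,u\rangle|\leq(1+\eps)\|u'\|^2+\big(\|u''\|^2+\eps\big)+\eps\leq1+3\eps.
\]
Since $u$ was arbitrary, the proposition follows from \eqref{eq:flat}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sparse}}\label{ss:sparse}

\begin{proof}
1. Let $S$ be the support of $u$. Let $H$ be the set of edges on the paths that start in $S$ and spell a reduced word of length at most $\ell$. Then $|H|\leq K\ell|S|\leq\beta n$. Since $\calS_n$ holds,
\[
b|H'|\leq(b+1)v(H')\qquad\text{for all }H'\subset H.
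\]
By Hall's theorem, each edge of $H$ can distribute $b$ tokens among its endpoints so that no vertex receives more than $b+1$ tokens. Regard the tokens as the edges of a bipartite multigraph between $H$ and the vertex set. This multigraph has maximal degree at most $b+1$, so by K\H{o}nig's theorem it has a proper edge colouring with colours $0,\dots,b$.

Let $H_k$ consist of the edges of $H$ that own a token of colour $k$. Each edge of $H$ lies in exactly $b$ of the sets $H_0,\dots,H_b$. The tokens of colour $k$ map $H_k$ injectively to incident vertices. Thus each component of $H_k$ has no more edges than vertices, and its fundamental group is trivial or cyclic.

2. Define $U_k(w)e_i=e_{wi}$ if the path from $i$ spelling $w$ lies in $H_k$, and $U_k(w)e_i=0$ otherwise. In particular $U_k(1)$ is the identity. Put $U_k(P)=\sum_wa_w\otimes U_k(w)$. This operator is a direct sum over the components of $H_k$, where untouched vertices count as components.

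Complete a component to a Schreier graph of $F$ by attaching an infinite tree at every missing edge. The result is the Schreier graph of $F/\Lambda$ with $\Lambda$ trivial or cyclic. A reduced path that enters an attached tree never returns. So the corresponding block of $U_k(P)$ is a compression of $\lambda_{F/\Lambda}(P)$, and Lemma~\ref{lem:cyclic} gives $\|U_k(P)\|\leq1$.

3. For $i\in S$ and $|w|\leq\ell$, the path from $i$ spelling $w$ lies in all but at most $\ell$ of the sets $H_k$. Consequently
\[
\Big\|U(P)u-\frac1{b+1}\sum_{k=0}^bU_k(P)u\Big\|\leq\sum_w\|a_w\|\,\frac{\ell}{b+1}\,\|u\|\leq\eps\|u\|.\qedhere
\]
\end{proof}

\section{Polynomial expansion}\label{s:weight}

We keep the parameters $b$, $\beta$ and the event $\calS_n$ from \S\ref{s:outliers}. It remains to find weights satisfying \eqref{eq:H1} and \eqref{eq:H2} with $\Omega_n=\calS_n$.

\subsection{Expansion of the weighted trace}

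Let $\sigma(H)=1$ if $H$ contains no dense subgraph, and $\sigma(H)=0$ otherwise. Define
\[
\mu(H)=\sum_{H'\subset H}(-1)^{|H\setminus H'|}\sigma(H').
\]
The number $\mu(H)$ depends only on the isomorphism type of $H$, and
\begin{equation}\label{eq:mobius}
|\mu(H)|\leq2^{|H|},\qquad\sum_{H'\subset H}\mu(H')=\sigma(H).
\end{equation}
With $M=2bm$, our weight is
\[
W_{m,n}=\sum_{H\subset G_n,\ |H|\leq M}\mu(H).
\]
In this section a \emph{tangle} is a union of dense subgraphs that are minimal under inclusion. The empty union is allowed.

\begin{lem}\label{lem:tangle}
If $\mu(H)\neq0$, then $H$ is a tangle. A nonempty tangle is dense, and so is each of its components.
\end{lem}

\begin{proof}
Suppose that some edge of $H$ lies in no minimal dense subgraph of $H$. Adding this edge to a subset of $H$ does not change $\sigma$, so the terms of $\mu(H)$ cancel in pairs.

For the second statement put $\phi(H)=|H|-(1+1/b)v(H)$. Then
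\[
\phi(H\cup H')\geq\phi(H)+\phi(H')-\phi(H\cap H').
\]
If $H'$ is minimal dense and not contained in $H$, then $\phi(H\cap H')\leq0<\phi(H')$, so $\phi(H\cup H')>\phi(H)$. By induction, $\phi>0$ on every nonempty tangle. Finally, $\phi$ is additive over components, so a minimal dense subgraph is connected. Hence each component of a tangle is itself a tangle.
\end{proof}

\begin{lem}\label{lem:H1}
For $C_0=C_0(r,b)$ large enough, \eqref{eq:H1} holds with $\Omega_n=\calS_n$.
\end{lem}

\begin{proof}
Take $C_0\geq4b/\beta$, so that $2M\leq\beta n$. By \eqref{eq:Z} it is enough to show that
\begin{equation}\label{eq:sieve}
|W_{m,n}-\one_{\calS_n}|\leq Z_m.
\end{equation}
Let $H_*$ be the union of all minimal dense subgraphs of $G_n$ with at most $M$ edges. By Lemma~\ref{lem:tangle}, only tangles contained in $H_*$ contribute to $W_{m,n}$. There are three cases.

If $H_*$ is empty, then $W_{m,n}=1$. Either $\calS_n$ holds, or there is a dense subgraph $H$ with $M<|H|\leq\beta n$, in which case $Z_m\geq1$.

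If $0<|H_*|\leq M$, then $\calS_n$ fails, and $W_{m,n}=\sigma(H_*)=0$ by \eqref{eq:mobius}.

If $|H_*|>M$, then again $\calS_n$ fails. Take a tangle that contributes to $W_{m,n}$, and add minimal dense subgraphs with at most $M$ edges until its size first exceeds $M$. The result is a dense subgraph $H$ with $M<|H|\leq2M$. Summing over all such $H$, we find
\[
|W_{m,n}|\leq\sum_H\sum_{H'\subset H}2^{|H'|}=\sum_H3^{|H|}\leq Z_m.
\]
This proves \eqref{eq:sieve} in every case.
\end{proof}

\begin{lem}\label{lem:H2}
For $C_0=C_0(r,b)$ large enough, \eqref{eq:H2} holds with $\pi_n=\rho_n$.
\end{lem}

\begin{proof}
We follow the counting argument of Nica \cite{Ni94} and Linial and Puder \cite{LP10}. Take $C_0\geq\max(4b,3r+1)$, so that $q\geq2M$. We have $\tr\rho_n(w)=\fix(w)-1$, where $\fix(w)$ is the number of fixed points of $\varphi_n(w)$.

The product $W_{m,n}\fix(w)$ is a sum over pairs consisting of a tangle $H$ with $|H|\leq M$ and a fixed point $i$. Let $\Theta$ be the union of $H$ and the closed path from $i$ spelling $w$; this path is a single vertex if $w=1$. Group the pairs by the isomorphism type of $\Theta$, with $H$ and $i$ marked. Suppose that $\Theta$ has $v$ vertices and $t_s$ edges labelled $s$, and put $t=\sum_st_s$. Both $v$ and $t$ are at most $3q$. For $n\geq3q$, the expected number of injective morphisms $\Theta\to G_n$ is $(n)_v/\prod_s(n)_{t_s}$.

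Therefore $n^{-1}\bbE[W_{m,n}\fix(w)]$ is a finite linear combination, with coefficients independent of $n$, of the functions
\begin{equation}\label{eq:term}
x^{1+t-v}\,\frac{\prod_{i<v}(1-ix)}{\prod_{s=1}^r\prod_{i<t_s}(1-ix)},\qquad x=1/n.
\end{equation}
The same is true of $n^{-1}\bbE W_{m,n}$, with $\Theta=H$.

By Lemma~\ref{lem:tangle}, each component of $H$ contains a cycle. So at most one component of $\Theta$ is a tree, and $1+t-v\geq0$. Multiplying \eqref{eq:term} by
\[
Q(x)=\prod_{i<3q}(1-ix)^r
\]
thus gives a polynomial of degree at most $3rq+1\leq C_0q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bound below is known \cite{BC23}; we include a short proof for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be normalized. It suffices to prove the theorem with $4\eps$ in place of $\eps$.

1. Lemmas~\ref{lem:H1} and~\ref{lem:H2} and Proposition~\ref{prop:outliers} verify the hypotheses of Theorem~\ref{thm:general} for the events $\calS_n$, with $\theta=1+3\eps$. Hence
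\begin{equation}\label{eq:upper}
\bbP\big(\calS_n\cap\{\|\rho_n(P)\|>1+4\eps\}\big)\leq CDe^{-cn}.
\end{equation}

2. Consider the tree on $F$ with edges $\{x,g_sx\}$, and fix one of its ends. Let $I_x$ be the set of the first $b$ vertices on the ray from $x$ to this end. Put $\chi_y(x)=b^{-1/2}\one\{y\in I_x\}$. Then $\sum_y\chi_y^2=1$, and $|I_x\cap I_{wx}|\geq b-\ell$ for $|w|\leq\ell$. For a unit vector $\xi\in\bbC^D\otimes\ell^2(F)$ it follows that
\[
\Big|\sum_y\langle\lambda(P)\chi_y\xi,\chi_y\xi\rangle-\langle\lambda(P)\xi,\xi\rangle\Big|\leq K\ell/b\leq\eps.
\]
Choose $\xi$ with $|\langle\lambda(P)\xi,\xi\rangle|\geq1-\eps$. Since $\sum_y\|\chi_y\xi\|^2=1$, some nonzero $\chi_y\xi$ has Rayleigh quotient of absolute value at least $1-2\eps$. Right translations commute with $\lambda$, so we obtain a vector $\xi'$ with this property supported on $\{|x|\leq b\}$.

Let $\calS_n'$ be the event that the points $wi$, for $|w|\leq b+\ell$ and $i\in\{1,2\}$, are all distinct. Exploring these boundedly many paths one step at a time shows that $\bbP(\calS_n')\geq1-C/n$. On $\calS_n'$, place a copy of $\xi'$ around the vertex $1$ and a copy of $-\xi'$ around the vertex $2$. The resulting vector has sum zero and the same Rayleigh quotient. So $\|\rho_n(P)\|\geq1-2\eps$ on $\calS_n'$.

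Together with \eqref{eq:upper} and Lemma~\ref{lem:dense}, this proves the theorem for $\Omega_n=\calS_n\cap\calS_n'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Let $D=\lfloor c'\sqrt n\rfloor$; smaller coefficients can be padded with zeros. The polynomials of degree at most $\ell$ and dimension $D$ form a real vector space of dimension $2KD^2$. Its unit sphere for the norm $\|\lambda(\cdot)\|$ has an $(\eps/K)$-net with at most $(1+2K/\eps)^{2KD^2}$ points. For small $c'$ this number is at most $e^{cn/2}$, where $c$ is the constant in \eqref{eq:main}.

Apply \eqref{eq:main} to each point of the net and take a union bound on $\Omega_n$. By \eqref{eq:trivial}, the estimate extends to the whole sphere with $2\eps$ in place of $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

For surfaces we use a theorem of Louder and Magee \cite{LM25}, who show that a surface group $\Gamma$ is $C^*$-residually free. This means that there are homomorphisms $f_j$ from $\Gamma$ to free groups such that
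\begin{equation}\label{eq:LM}
\limsup_{j\to\infty}\|\lambda(f_j(z))\|\leq\|\lambda_\Gamma(z)\|,\qquad z\in\bbC[\Gamma],
\end{equation}
where $\lambda_\Gamma$ is the regular representation of $\Gamma$. The inequality extends to fixed matrix coefficients, because $*$-homomorphisms of $C^*$-algebras are completely contractive.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
1. We start with graphs. By Petersen's theorem, a $2r$-regular graph on $N$ vertices is the Schreier graph of a permutation representation $\pi$ of $F$. The Schreier graph of $\pi\otimes U$ is a cover of degree $n$. Its new eigenvalues are those of $\rho_n(P)$, where $P$ is given by \eqref{eq:adj}. This polynomial has degree one and dimension $N$, and $\|\lambda(P)\|=2\sqrt{2r-1}$. For $n\geq C\log N$ with $C$ large, Theorem~\ref{thm:main} gives the required bound with positive probability.

2. Now let $X=\Gamma\backslash\bbH$, with a bounded fundamental domain $\mathcal F$. We reduce to a polynomial as in \cite[\S3]{HMT25}. For a unitary representation $\tau$ of $\Gamma$, let $\calA_\tau$ be the integral operator with kernel $\one\{d(z,z')\leq1\}$ on sections of the associated flat bundle. Then
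\[
\calA_\tau=\sum_\gamma a_\gamma\otimes\tau(\gamma).
\]
The sum is finite, and the $a_\gamma$ are Hilbert--Schmidt operators on $L^2(\mathcal F)$ with nonnegative kernels that do not depend on $\tau$. On a Laplace eigensection with eigenvalue $E\in[0,1/4]$, the operator $\calA_\tau$ acts by the scalar
\[
\omega(E)=4\sqrt2\int_0^1\cosh\big(u\sqrt{1/4-E}\big)\sqrt{\cosh1-\cosh u}\,du.
\]
The function $\omega$ is strictly decreasing, and $\|\calA_{\lambda_\Gamma}\|=\omega(1/4)$. Put
\[
\eta=\big(\omega(1/4-\eps)-\omega(1/4)\big)/6.
\]

Choose a projection $\Pi$ of finite rank $D_0$ such that $a'_\gamma=\Pi a_\gamma\Pi$ satisfies $\sum_\gamma\|a_\gamma-a'_\gamma\|\leq\eta$. Apply \eqref{eq:LM} to $\sum_\gamma a'_\gamma\otimes\gamma$. This gives a homomorphism $f$ from $\Gamma$ to a free group $F$, which we may take of finite rank at least two, with
\[
\|\calA_{\lambda\circ f}\|\leq\omega(1/4)+3\eta.
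\]
All choices so far depend only on $X$ and $\eps$.

3. Let $\pi$ be the $N$-dimensional permutation representation of $\Gamma$ defining $X'$. The kernels $a_\gamma$ are nonnegative and $\lambda\circ f$ is a permutation representation. Taking pointwise norms in $\bbC^N$ therefore shows that
\[
\|\calA_{\pi\otimes(\lambda\circ f)}\|\leq\|\calA_{\lambda\circ f}\|.
\]
Hence the polynomial
\[
P=\sum_\gamma\big(a'_\gamma\otimes\pi(\gamma)\big)\otimes f(\gamma)
\]
satisfies $\|\lambda(P)\|\leq\omega(1/4)+4\eta$. It has dimension $D_0N$, and its degree is bounded independently of $X'$. For $n\geq C\log N$, Theorem~\ref{thm:main} provides $\varphi_n$ with $\|\rho_n(P)\|<\omega(1/4)+5\eta$. For this $\varphi_n$,
\[
\|\calA_{\pi\otimes(\rho_n\circ f)}\|<\omega(1/4)+6\eta=\omega(1/4-\eps).
\]

The permutation representation $\pi\otimes(U\circ f)$ defines a cover of $X'$ of degree $n$. Its new functions are the sections associated with $\pi\otimes(\rho_n\circ f)$. By the last display, none of them is an eigenfunction with eigenvalue in $[0,1/4-\eps]$.
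\end{proof}

\end{document}
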